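# Scaling Limit of Weakly Vertex-Reinforced Random Walks on $\mathbb Z$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vertex-reinforced random walk on $\mathbb Z$ with a non-decreasing weight $w(k)\sim k^\alpha$, $0<\alpha<1/2$. This walk is known to be recurrent, and we determine its scaling limit. Almost surely its extrema are asymptotic to $\pm R_n$, where $R_n$ is a deterministic multiple of $n^{(1-2\alpha)/(2-2\alpha)}$, and its local time has an explicit deterministic profile. On the time scale $R_n^2$ after a large deterministic time $n$, the walk converges to a stationary diffusion of Bessel type on $[-1,1]$. Following Liu and Wang, we split the accumulated drift into local drifts and show that it is proportional to the range. The Markovian Ray–Knight structure that they use is absent here, and we replace it by two monotone comparisons that point in opposite directions.

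## 1. Introduction and Main Results

Let $w:\{0,1,2,\dots\}\to(0,\infty)$ be a weight function. The vertex-reinforced random walk (VRRW) on $\mathbb Z$ starts from $X_0=0$ and moves according to
$$
\mathbb P(X_{n+1}=X_n\pm1\mid\mathcal F_n)=\frac{w(Z_n(X_n\pm1))}{w(Z_n(X_n-1))+w(Z_n(X_n+1))},\tag{1.1}
$$
where $Z_n(x)=\#\{0\le k\le n:X_k=x\}$ and $(\mathcal F_n)$ is the natural filtration. We assume throughout that
$$
w\text{ is non-decreasing and }\lim_{k\to\infty}k^{-\alpha}w(k)=1\text{ for some }\alpha\in(0,1/2).\tag{1.2}
$$
The value $1$ is a normalization, since multiplying $w$ by a constant does not change the walk.

The model is due to Pemantle [P92]. For $w(k)=k+1$ the walk is eventually confined to five sites [PV99, Ta04]. Volkov [V06] showed that the range is infinite when $w(k)\sim k^\alpha$ with $\alpha<1$. For $\alpha<1/2$, Schapira [Sc12] proved a zero-one law, and Chen and Kozma [CK14] and Singh [Si14] proved recurrence. These results leave open how far the walk travels in $n$ steps and where it is at time $n$. To our knowledge, even the growth exponent of the range has not been determined for any $\alpha\in(0,1/2)$.

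Much more is known when the interaction acts on edges. For edge weights $w(k)\sim k^\alpha$, $0<\alpha<1$, Tóth [T97] found a deterministic local time profile and a limit law for the position at independent geometric times, on the scale $n^{(1-\alpha)/(2-\alpha)}$. Asymptotically constant edge weights lead to Brownian motion perturbed at extrema [KMP23, LW24]. Kosygina, Marêché, Mountford and Peterson [KMMP26] recently derived functional limit theorems for a wide class of walks from joint Ray–Knight theorems.

In the edge models, the steps taken from different sites come from independent urns, so the edge local times form Markov chains in space. In (1.1), a step from $x$ also depends on the visits to $x\pm1$ that came from $x\pm2$. The urns therefore interact, and this Markov structure is lost. In the present work we obtain the scaling limit without it, for all weights satisfying (1.2).

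### 1.1. Main Results

Set
$$
\beta=\frac1{1-2\alpha},\qquad \nu=\frac1{\beta+1}=\frac{1-2\alpha}{2-2\alpha},\qquad \varrho(u)=(1-|u|)^{\beta-1}.
$$

**Definition 1.1.** Let $\mathcal LF=(\varrho F')'/(2\varrho)$. Let $\mathcal D$ consist of those $F\in C[-1,1]$ for which $\varrho F'$ is $C^1$ on $(-1,1)$ and tends to $0$ at $\pm1$, and $\mathcal LF$ extends continuously to $[-1,1]$. We denote by $Y$ the Feller diffusion on $[-1,1]$ with generator $(\mathcal L,\mathcal D)$, started from its invariant law $\pi(du)=\frac\beta2\varrho(u)\,du$.

Away from the origin, $1-|Y|$ behaves as a Bessel process of dimension $\beta$. The endpoints are instantaneously reflecting if $\alpha<1/4$ and are entrance points otherwise; see [IM65] for the general theory. The transition law converges weakly to $\pi$ from every starting point. The convergence is uniform in the starting point, because the transition law is stochastically increasing in it.

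We use one earlier result on the VRRW.

**Theorem 1.1** ([Si14, Theorem 1.1]). *If $w$ is non-decreasing and $w(k)=o(k^{\alpha'})$ for some $\alpha'<1/2$, then almost surely the VRRW visits every site infinitely often.*

Write $S_n=\max_{k\le n}X_k$ and $I_n=\min_{k\le n}X_k$. Our first result is a shape theorem.

**Theorem 1.2.** *Assume (1.2). There is a deterministic $\gamma=\gamma(w)\in(0,\infty)$ such that, with*
$$
R_n=\Big[\frac{\beta+1}{2}\Big(\frac{\beta}{2\gamma}\Big)^{\beta}n\Big]^{\nu},
$$
*almost surely $S_n/R_n\to1$, $I_n/R_n\to-1$, and*
$$
\sup_{x\in\mathbb Z}\left|\frac{R_n}{n}Z_n(x)-\frac{\beta+1}{2}\Big(1-\frac{|x|}{R_n}\Big)_+^{\beta}\right|\longrightarrow0 .
$$

The second is a functional limit theorem at deterministic times.

**Theorem 1.3.** *Assume (1.2). Then*
$$
\Big(\frac{X_{n+\lfloor tR_n^2\rfloor}}{R_n}\Big)_{t\ge0}\Longrightarrow (Y_t)_{t\ge0}
$$
*in the Skorohod topology on $D([0,\infty))$. In particular, $X_n/R_n\Rightarrow\pi$. The same convergence holds conditionally on any events $A_n\in\mathcal F_{m_n}$ with $\liminf\mathbb P(A_n)>0$ and $(n-m_n)/R_n^2\to\infty$.*

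Since $R_n^2=o(n)$, the positions at times $\lfloor nt_1\rfloor,\dots,\lfloor nt_p\rfloor$ are asymptotically independent for $0<t_1<\dots<t_p$. Thus no process limit exists on the time scale $n$. A similar separation of time scales occurs for the self-repelling walk with directed edges [MM23]. The constant $\gamma$ is defined in (3.2), and we have no closed formula for it. We do not treat $\alpha\ge1/2$.

Our plan is taken from Liu and Wang [LW24]. They regroup the accumulated drift by location and show that it equals a constant times the signed range, up to a small error. Their errors are controlled by discarding rarely visited sites, and by truncated martingale estimates combined with a union bound. We apply this plan to the walk in its natural scale, whose martingale properties were exploited in [D90, CK14, Si14].

The new difficulty is the law of large numbers for the local drifts. Placing a reflecting wall behind the walker makes every local drift larger, which gives an upper bound. The wall also makes the local times at hitting times smaller. We show that these local times are asymptotically an increasing function of the accumulated drift, so the second comparison gives the matching lower bound. The monotone coupling is a version of the one in [Ta11, BSS14].

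### 1.2. Organization of the Paper

Section 2 deduces both theorems from four lemmas. Section 3 introduces the reflected walks, the coupling and the constant $\gamma$. The four lemmas are proved in Section 4.

### 1.3. Notation

1. The edge $\{x,x+1\}$ is called edge $x$. Its resistance $r_n(x)=1/[w(Z_n(x))w(Z_n(x+1))]$ is non-increasing in $n$ and is at most $b:=w(0)^{-2}$.
2. We set $\xi_k(x)=1$ if the step from time $k$ to $k+1$ crosses edge $x$ rightwards, $\xi_k(x)=-1$ if it crosses leftwards, and $\xi_k(x)=0$ otherwise. The number of crossings is $\mathcal E_n(x)=\sum_{k<n}|\xi_k(x)|$.
3. The hitting time of $x$ is $\tau_x$, and $\theta_N=\tau_N\wedge\tau_{-N}$.
4. We put $\phi(t)=(t_+/\beta)^\beta$. This function is convex and satisfies $\phi'=\phi^{2\alpha}$.
5. Positive constants $c,C$ may change from line to line. They depend only on $w$ and on parameters fixed in the argument at hand.

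## 2. Shape Theorem and Diffusion Limit: Proofs of Theorems 1.2 and 1.3

Define the *local drift* and the *clock* of edge $x$ by
$$
D_n(x)=\sum_{k<n}r_k(x)\xi_k(x),\qquad \sigma_n(x)=\sum_{k<n}r_k(x)|\xi_k(x)|.
$$
By (1.1), the walk chooses between its two adjacent edges with probabilities proportional to $1/r_k$. Hence
$$
M_n(x)=\sum_{k<n}\mathbf 1_{\{X_k>x\}}\sum_v r_k(v)\xi_k(v)
$$
is a martingale with increments bounded by $b$. It counts all crossings of the edges $v>x$ and the leftward crossings of edge $x$. Therefore
$$
\sigma_n(x)=D_n(x)+2\sum_{v>x}D_n(v)-2M_n(x).\tag{2.1}
$$
For $v<x$, this gives
$$
\sigma_n(v)-\sigma_n(x)=D_n(v)+2\sum_{v<i<x}D_n(i)+D_n(x)-2M_n(v)+2M_n(x).\tag{2.2}
$$

Successive crossings of an edge alternate in direction and have non-increasing resistances. Thus
$$
|D_n(x)-D_m(x)|\le r_m(x)\quad(m\le n),\qquad D_n(x)\ge0\quad(x\ge0).\tag{2.3}
$$
By recurrence, $\Delta_x=\lim_nD_n(x)$ exists, and $|D_n(x)-\Delta_x|\le r_n(x)$.

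Counting arrivals and departures gives
$$
0\le 2Z_n(x)-\mathcal E_n(x-1)-\mathcal E_n(x)\le2 .\tag{2.4}
$$
Combining (2.4) with (1.2), we obtain
$$
r_n(x)\le C(1+\mathcal E_n(x))^{-2\alpha},\qquad
c\,\sigma_n(x)^\beta\le\mathcal E_n(x)\le C\sigma_n(x)\Big(1+\max_{|v-x|\le1}\mathcal E_n(v)\Big)^{2\alpha}.\tag{2.5}
$$
The lower bound on $\mathcal E_n(x)$ follows by summing the first inequality over the crossings of edge $x$.

**Step 1: The martingale term.**

**Lemma 2.1.** *Almost surely, $\max_{n\le\theta_N}\sup_x|M_n(x)|=O(N^{1-\alpha/4})$.*

By (2.2) and (2.3), the clocks of neighboring edges then differ by $O(N^{1-\alpha/4})$ up to time $\theta_N$.

**Step 2: From clocks to local times.**

**Lemma 2.2.** *Almost surely, $\max_{n\le\theta_N}\sup_x|\mathcal E_n(x)-\phi(\sigma_n(x))|=o(N^\beta)$.*

**Step 3: The accumulated drift.** The next lemma is the counterpart of the drift approximation in [LW24].

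**Lemma 2.3.** *There is a deterministic $\gamma\in(0,\infty)$ such that, almost surely,*
$$
\sup_{x\ge0}\Big|\sum_{v\ge x}D_n(v)-\gamma(S_n-x)_+\Big|=o(S_n).
$$

**Step 4: Proof of Theorem 1.2.** Given $n$, put $N=1+\max(S_n,-I_n)$, so that $n\le\theta_N$. Apply (2.1) and Lemmas 2.1 and 2.3 to $X$ and to $-X$. Uniformly in $x\ge0$,
$$
\sigma_n(x)=2\gamma(S_n-x)_++o(N),\qquad \sigma_n(-x-1)=2\gamma(-I_n-x)_++o(N).
$$
Since $\sigma_n(0)-\sigma_n(-1)=o(N)$ and $\gamma>0$, we get $S_n\sim-I_n\sim N$. Lemma 2.2 and (2.4) now give, uniformly in $x$,
$$
Z_n(x)=\phi\big(2\gamma(N-|x|)\big)+o(N^\beta).
$$
Summing over $|x|\le N$ yields $n\sim\frac{2N}{\beta+1}\phi(2\gamma N)$, that is, $N\sim R_n$. The stated profile follows. $\square$

**Step 5: Time spent near the extrema.** Theorem 1.2 does not exclude traps near the ends of the range on the shorter time scale $R_n^2$. The following lemma does. Fix $K>0$ and put $n_\pm=n\pm\lceil KR_n^2\rceil$.

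**Lemma 2.4.** *For every $\eta>0$,*
$$
\lim_{\varepsilon\to0}\limsup_{n\to\infty}\mathbb P\Big(\#\{k\in[n_-,n_+):|X_k|\ge(1-\varepsilon)R_n\}>\eta R_n^2\Big)=0 .
$$

**Step 6: Proof of Theorem 1.3.** Write $R=R_n$, $\kappa_n=\phi(2\gamma R)^{2\alpha}$, and $Y^n_t=X_{n+\lfloor tR^2\rfloor}/R$ for $|t|\le K$. As $n_\pm/n\to1$, Theorem 1.2 shows that almost surely, for each $\varepsilon>0$,
$$
\kappa_n\,\varrho(x/R)\,r_k(x)\to1\quad\text{uniformly in }k\in[n_-,n_+],\ |x|\le(1-\varepsilon)R.\tag{2.6}
$$

Call $F$ a test function if $g=\varrho F'$ is $C^1$ with compact support in $(-1,1)$, and extend $F$ by constants outside $[-1,1]$. For such $F$ set
$$
Q_k=\frac{\kappa_n}{R}\sum_xg(x/R)\big(D_k(x)-D_{n_-}(x)\big),\qquad n_-\le k\le n_+ .
$$
An alternating sum of monotone non-negative terms is bounded in absolute value by its largest term. Applying this to the terms $r_{n_-}(x)-r_l(x)$ gives
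$$
\Big|D_k(x)-D_{n_-}(x)-r_{n_-}(x)\big(\mathbf 1_{\{X_k>x\}}-\mathbf 1_{\{X_{n_-}>x\}}\big)\Big|\le r_{n_-}(x)-r_k(x).
$$
By (2.6), the right side is $o(1/\kappa_n)$ on the support of $g(\cdot/R)$. A Riemann sum approximation then gives, uniformly in $k$,
$$
Q_k=F(X_k/R)-F(X_{n_-}/R)+o(1).
$$
The increments of $Q$ are $O(1/R)$. On $\{X_k=x\}$ their conditional mean is
$$
\frac{\kappa_n}{R}\cdot\frac{g(x/R)-g((x-1)/R)}{r_k(x)^{-1}+r_k(x-1)^{-1}}=\frac{\mathcal LF(x/R)+o(1)}{R^2}.
$$

To make these bounds deterministic, stop when the error in (2.6) first exceeds a tolerance that tends to zero sufficiently slowly. With probability tending to one, this does not happen by time $n_+$. Thus $F(Y^n_t)-F(Y^n_{-K})-\int_{-K}^t\mathcal LF(Y^n_s)\,ds$ differs by $o(1)$, in probability, from a martingale with $O(R^2)$ increments of size $O(1/R)$. In particular, $F(Y^n)$ is tight and has continuous limits.

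The identity function is a uniform limit of test functions on $[-1,1]$, and $\sup|Y^n|\le1+o(1)$. Hence $Y^n$ is also tight with continuous limits. By a diagonal argument in $K$, every subsequence has a further limit $(\widetilde Y_t)_{t\in\mathbb R}$ with values in $[-1,1]$. This limit solves the martingale problem for $\mathcal L$ on test functions. By Lemma 2.4, it spends zero Lebesgue time at $\pm1$.

Now let $F\in\mathcal D$. Since $g'=2\varrho\,\mathcal LF$ and $g(\pm1)=0$, we have $|g(u)|\le C(1-|u|)^\beta$. Multiply $g$ by a smooth cutoff that equals $1$ for $|u|\le1-2\varepsilon$, vanishes for $|u|\ge1-\varepsilon$, and has derivative $O(1/\varepsilon)$. This produces test functions $F_\varepsilon\to F$ uniformly. The functions $\mathcal LF_\varepsilon$ are uniformly bounded and converge to $\mathcal LF$ on $(-1,1)$. By bounded convergence, $\widetilde Y$ solves the martingale problem on all of $\mathcal D$.

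Consequently $\widetilde Y$ is Markov with the semigroup of $Y$ [EK86, Theorem 4.4.1]. It is defined for all negative times, so uniform convergence to equilibrium forces $\widetilde Y_t\sim\pi$ for every $t$. This identifies the limit.

Finally, $m_n\le n_-$ for large $n$. Conditioning on $A_n$ therefore preserves the martingales above, and it multiplies the exceptional probabilities by a bounded factor. The conditional statement follows from the same argument. $\square$

## 3. Reflected Walks, Monotone Coupling

### 3.1. Reflected Walks

Let $U_x(k)$, for $x\in\mathbb Z$ and $k\ge1$, be independent uniform variables on $[0,1]$. We realize the VRRW by letting it step right on its $k$-th visit to $x$ exactly when $U_x(k)$ is at most the probability of a right step in (1.1).

For $a\in\mathbb Z$, the *reflected walk* $X^a$ starts at $a$, always steps right from $a$, and otherwise obeys the same rule with its own local times. Its quantities carry a superscript $a$, and hitting times always refer to the walk under consideration. Relations (2.1)–(2.5) hold for $X^a$ on the edges $x\ge a$, where $M^a(x)$ is a martingale and $D^a(x)\ge0$.

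Let $\mathscr R_x(k)$ denote the number of right steps among the first $k$ departures from $x$.

**Lemma 3.1.** *Let $X'$ be a VRRW started at a site $\le a$, or one of the walks $X^{a'}$ with $a'\le a$, built from the same uniform variables. Then $\mathscr R^a_x(k)\ge\mathscr R'_x(k)$ whenever $x\ge a$ and both sides are defined.*

*Proof.* Suppose not. Choose the violation $(x,k)$ whose departure is made earliest by $X'$. Then $x>a$. On their $k$-th visits to $x$, both walks have already made the same numbers $i$ of left steps and $j$ of right steps from $x$. Moreover, $X'$ next steps right and $X^a$ steps left. We compare the neighboring local times at these two moments.

For either walk, the local time at $x-1$ is the index of its $(i+1)$-th right departure from $x-1$. Call these indices $t'$ and $t^a$. If $t^a>t'$, then $(x-1,t')$ is an earlier violation. So $t^a\le t'$.

Likewise, the local time at $x+1$ is the index of the $j$-th left departure from $x+1$, or zero if $j=0$. Call these indices $s'$ and $s^a$. If $s^a<s'$, then $(x+1,s^a)$ is an earlier violation. So $s^a\ge s'$.

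As $w$ is non-decreasing, the probability of a right step is at least as large for $X^a$ as for $X'$. Both walks use $U_x(k)$, which is a contradiction. $\square$

### 3.2. Two Comparisons

**Lemma 3.2.** *Almost surely, $X^a$ visits every site $x\ge a$ infinitely often. For $X'$ as in Lemma 3.1,*
$$
\Delta^a_x\ge\Delta'_x\quad(x\ge a),\qquad\qquad \mathcal E^a_{\tau_N}(x)\le\mathcal E'_{\tau_N}(x)\quad(a\le x<N).
$$

*Proof.* Suppose that with positive probability $X^a$ follows some finite path and never visits $a$ afterwards. The VRRW started at $a$ follows that path with positive probability, and then has the same transition probabilities until it returns to $a$. This contradicts Theorem 1.1. So $X^a$ visits $a$ infinitely often. Comparing with that VRRW in Lemma 3.1 shows that infinitely many visits to $x$ entail infinitely many visits to $x+1$.

Let $H_x(m)$ be the local time at $x$ at the moment of the $m$-th visit to $x+1$. Pair each rightward crossing of edge $x$ with the next leftward crossing. The local time at $x$ does not change between the two, so
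$$
\Delta_x=\sum_{m\ge1}\Big(\frac1{w(m-1)}-\frac1{w(m)}\Big)\frac1{w(H_x(m))}.\tag{3.1}
$$
Now $H_x(m)$ is the index of the $p$-th right departure from $x$, where $p=m-\mathscr R_{x+1}(m-1)$. Lemma 3.1 gives $H^a_x(m)\le H'_x(m)$, and the first comparison follows.

For the second, write $\mathcal E_{\tau_N}(x)=2p_x-1$. Then $p_{N-1}=1$. For $a<x<N$, the number $p_{x-1}-1$ counts the left departures from $x$ before its $p_x$-th right departure. Lemma 3.1 and downward induction give $p^a_x\le p'_x$. $\square$

### 3.3. Stationary Sequences

For fixed $m\ge0$, the sequence $(\Delta_x^{x-m})_{x\in\mathbb Z}$ is a bounded shift-equivariant function of the uniform variables. It is therefore stationary and ergodic. By Lemma 3.2 it decreases in $m$ to a stationary ergodic sequence $(\Delta^*_x)$. Define
$$
\gamma=\mathbb E\Delta_0^*=\lim_{m\to\infty}\mathbb E\Delta^0_m\le b.\tag{3.2}
$$
For $x\ge m$ we have $\max(\Delta_x,\Delta_x^*)\le\Delta^0_x\le\Delta_x^{x-m}$. Apply the ergodic theorem and then let $m\to\infty$. Almost surely,
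$$
\frac1N\sum_{0\le x<N}\Delta^0_x\to\gamma,\qquad \limsup_{N\to\infty}\frac1N\sum_{0\le x<N}\Delta_x\le\gamma.\tag{3.3}
$$

Next put $\zeta_x^L=\mathcal E^x_{\tau_{x+L}}(x)\ge1$. This variable depends only on the uniform variables at sites strictly between $x$ and $x+L$. By Lemma 3.2, for $X$ and for any $X^a$ with $a\le x$,
$$
\mathcal E_{\tau_N}(x)\ge\zeta_x^L\qquad\text{when }x\ge0\text{ and }x+L\le N.\tag{3.4}
$$
This controls the rarely crossed edges.

**Lemma 3.3.** *For both $X$ and $X^0$, almost surely $\sum_{0\le x<N}r_{\tau_N}(x)=o(N)$.*

*Proof.* By (2.5), (3.4) and the ergodic theorem, the upper limit of the sum divided by $N$ is at most $C\,\mathbb E[(\zeta_0^L)^{-2\alpha}]$, for every $L$. Recurrence of $X^0$ gives $\zeta_0^L\to\infty$ almost surely, so this bound tends to zero. $\square$

## 4. Approximations of Accumulated Drift

The estimates in Sections 4.1 and 4.2 are proved for both $X$ and $X^0$. For the latter, edges are restricted to $x\ge0$, and $\theta_N=\tau_N$.

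### 4.1. Typical Events, Lemma 2.1

For integers $N,j_0\ge1$, let $G_{N,j_0}$ be the event that
$$
|M_n(x)|\le j^{1-\alpha/4}\quad\text{and}\quad\sigma_n(x)\le4bj\qquad\text{for all }j\ge j_0,\ x\ge N-j,\ n\le\tau_N .
$$

**Lemma 4.1.** *We have $\mathbb P(G_{N,j_0}^c)\le C\exp(-j_0^{\alpha/5})$. On $G_{N,j_0}$,*
$$
\mathcal E_{\tau_N}(x)\le Cj^\beta\qquad\text{for all }j\ge j_0,\ x\ge N-j.\tag{4.1}
$$

*Proof.* For the probability bound we may assume that $j_0$ is large. Fix $j\ge j_0$. Let $T$ be the minimum of $\tau_N$ and the first time at which $\sigma_n(x)>4bj$ for some $x\ge N-j$. All these clocks are at most $5bj$ at time $T$.

Consider the sum of the squared resistances over the crossings of one such edge before $T$. The first $\lceil\sqrt j\rceil$ crossings contribute at most $C\sqrt j$. The others have resistance at most $Cj^{-\alpha}$ by (2.5), so they contribute at most $Cj^{1-\alpha}$. Only $j$ of these edges can be crossed. Hence, for $x\ge N-j$, the sum $[M(x)]_T$ of the squared increments is at most $Cj^{2-\alpha}$.

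Since $e^{t-t^2}\le1+t$ for $t\ge-1/2$, the process $\exp(\lambda M_n(x)-\lambda^2[M(x)]_n)$ is a supermartingale when $|\lambda|b\le1/2$. Taking $\lambda=\pm j^{\alpha/2-1}$ gives
$$
\mathbb P\Big(\max_{n\le T}|M_n(x)|>j^{1-\alpha/4}\Big)\le Ce^{-j^{\alpha/4}} .
$$
Suppose none of these events occurs for $N-j\le x<N$. Then (2.1) gives $\sigma_T(x)\le2bj+2j^{1-\alpha/4}\le4bj$, so $T=\tau_N$. A union bound over $x$ and $j$ proves the first claim.

Let $B_j=1+\max_{x\ge N-j}\mathcal E_{\tau_N}(x)$. On $G_{N,j_0}$, (2.5) gives $B_j\le CjB_{j+1}^{2\alpha}$ for $j\ge j_0$. As $\sup_jB_j<\infty$ and $2\alpha<1$, iteration yields
$$
\log B_j\le\sum_{i\ge0}(2\alpha)^i\log\big(C(j+i)\big)\le\beta\log j+C .\qquad\square
$$

The last iteration is close in spirit to the domino argument of [Sc12], and it recovers the tightness of $Z_{\tau_N}(N-1)$ proved there.

*Proof of Lemma 2.1.* By Borel–Cantelli, $G_{N,N}$ occurs for all large $N$. Take $j=2N$, and note that $M_n(x)=M_n(-N)$ for $x\le-N$ and $n\le\theta_N$. $\square$

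### 4.2. Local Times as a Function of Clocks, Lemma 2.2

*Proof of Lemma 2.2.* By Section 4.1, almost surely, for all large $N$, all $n\le\theta_N$ and all $x$,
$$
\sigma_n(x)\le CN,\qquad\mathcal E_n(x)\le CN^\beta,\qquad|\sigma_n(x)-\sigma_n(x+1)|\le d_N:=CN^{1-\alpha/4}.
$$
We improve crude bounds by a fixed number of iterations of the identity
$$
\mathcal E_n(x)=\sum_{k<n}\frac{\sigma_{k+1}(x)-\sigma_k(x)}{r_k(x)}.\tag{4.2}
$$
Fix $\varepsilon\in(0,1)$. The inequalities below are asserted for all $x$ and all $n\le\theta_N$, with $N$ large.

*Upper bound.* Suppose that $\mathcal E_n(x)\le\Lambda\phi(\sigma_n(x)+h)$, where $\Lambda\ge1$ and $h\ge\varepsilon N$. This holds initially with $h=\varepsilon N$ and a constant $\Lambda=\Lambda_0(\varepsilon)$. By (2.4), both endpoints of edge $x$ have local time at most $1+\Lambda\phi(\sigma_n(x)+h+d_N)$. By (1.2),
$$
1/r_n(x)\le(1+\varepsilon)\Lambda^{2\alpha}\phi'(\sigma_n(x)+h+d_N).
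$$
Insert this in (4.2) and use the convexity of $\phi$. The assumed bound then holds with $(\Lambda,h)$ replaced by $((1+\varepsilon)\Lambda^{2\alpha},\,h+d_N)$. After a number of iterations depending only on $\varepsilon$ and $w$,
$$
\mathcal E_n(x)\le(1+\varepsilon)^{\beta+1}\phi(\sigma_n(x)+2\varepsilon N).
$$

*Lower bound.* Suppose that $\mathcal E_n(x)\ge\Lambda\phi(\sigma_n(x)-h)$ with a constant $\Lambda\in(0,1]$. By (2.5), this holds initially with $h=0$. Both endpoints then have local time at least $\Lambda\phi(\sigma_n(x)-h-d_N)$, which is large if $\sigma_n(x)\ge h+2d_N$. Hence, in all cases,
$$
1/r_n(x)\ge(1-\varepsilon)\Lambda^{2\alpha}\phi'(\sigma_n(x)-h-2d_N).
$$
Clock increments are at most $b\le d_N$. So (4.2) gives the assumed bound with parameters $((1-\varepsilon)\Lambda^{2\alpha},\,h+3d_N)$. After a fixed number of iterations,
$$
\mathcal E_n(x)\ge(1-\varepsilon)^{\beta+1}\phi(\sigma_n(x)-\varepsilon N).
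$$

Since $\sigma_n(x)\le CN$ and $\varepsilon$ is arbitrary, the lemma follows. $\square$

For $X^0$, each iteration loses one edge next to the wall. The conclusion of Lemma 2.2 therefore holds for $X^0$ uniformly over $x\ge\sqrt N$.

### 4.3. Law of Large Numbers for Local Drifts, Lemma 2.3

*Proof of Lemma 2.3.* We first check that the constant $\gamma$ in (3.2) is positive. By Lemma 4.1 with a fixed large $j_0$, there is a constant $A$ such that $\mathbb P(H_x(1)\le A)\ge1/2$ for all $x\ge0$. Let $m_0$ be the first integer with $w(m_0)>w(0)$.

Given $\mathcal F_{\tau_{x+1}}$ and $H_x(1)\le A$, the walk next makes $m_0-1$ round trips from $x+1$ to $x+2$ with probability bounded below. In that case $H_x(m_0)\le A$. By (3.1), $\inf_{x\ge0}\mathbb E\Delta_x>0$. Since $\Delta_x\le\Delta_x^0$, we obtain $\gamma>0$.

By (2.3) and Lemma 3.3, for both $X$ and $X^0$,
$$
\sup_{x\ge0}\Big|\sum_{v\ge x}D_n(v)-\sum_{x\le v<S_n}\Delta_v\Big|\le\sum_{0\le v<S_n}r_n(v)=o(S_n).\tag{4.3}
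$$
It remains to prove that $\Gamma(N):=\sum_{0\le v<N}\Delta_v\sim\gamma N$. The upper bound is in (3.3).

From (2.1), (4.3) and Lemma 2.1, uniformly in $n\le\theta_N$ and $x\ge0$,
$$
\sigma_n(x)=2\sum_{x\le v<S_n}\Delta_v+o(N).\tag{4.4}
$$
The same holds for $X^0$, and then (3.3) gives
$$
\sigma^0_{\tau_N}(x)=2\gamma(N-x)+o(N),\qquad0\le x\le N.\tag{4.5}
$$

Consider those $N$ for which $\theta_N=\tau_N$, and take $x=\lceil\sqrt N\rceil$. Apply Lemma 2.2 to both walks, together with the second comparison in Lemma 3.2:
$$
\phi(2\Gamma(N))+o(N^\beta)=\mathcal E_{\tau_N}(x)\ \ge\ \mathcal E^0_{\tau_N}(x)=\phi(2\gamma N)+o(N^\beta).
$$
Thus $\Gamma(N)\ge\gamma N-o(N)$ along these $N$. Let $\Gamma^-$ be the corresponding sum for $-X$. By symmetry, $\Gamma^-(N)\ge\gamma N-o(N)$ along those $N$ for which $\theta_N=\tau_{-N}$.

Now let $N$ be arbitrary and $n=\theta_N$. Apply (4.4) to $X$ and to $-X$, and use $\sigma_n(0)-\sigma_n(-1)=o(N)$. This gives
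$$
\Gamma(S_n)=\Gamma^-(-I_n)+o(N).
$$
One of $S_n$ and $-I_n$ equals $N$, so both sides are at least $\gamma N-o(N)$. Since $\Gamma(N)\ge\Gamma(S_n)$, the lower bound holds along all $N$. $\square$

### 4.4. Control near the Extrema, Lemma 2.4

We need estimates at distances $o(R)$ behind the running maximum. Put $j_0=\lceil(\log R)^{6/\alpha}\rceil$.

**Lemma 4.2.** *Let $\delta,\eta'>0$. There are $c,C>0$ such that, for all large $R$, with probability at least $1-\eta'$ the following bounds hold for every $1\le N\le2R$:*
$$
\max_{x\ge N-j}\mathcal E_{\tau_N}(x)\le C(j\vee j_0)^\beta\quad(j\ge1),\qquad
\mathcal E_{\tau_N}(N-j)\ge c\,j^\beta(j/R)^\delta\quad(1\le j\le N).
$$

*Proof.* The upper bound follows from Lemma 4.1 and a union bound over $N$. The lower bound is trivial for $j<2j_0$, since the edge has been crossed. By (3.4), it suffices to bound $\zeta_x^j$ from below for $0\le x\le2R$ and for powers of two $j\in[j_0,2R]$.

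By (4.5) and (2.5), $\inf_L\zeta_0^L/L^\beta>0$ almost surely. Choose $c_1>0$ such that $\mathbb P(\zeta_0^L\ge c_1L^\beta)\ge1/2$ for all $L$. For a large constant $m_1$, set
$$
m=m_1+\lceil3\log_2(2R/j)\rceil,\qquad L=\lfloor j/(m+1)\rfloor .
$$
Call the block $[iL,(i+1)L]$ good if $\zeta^L_{iL}\ge c_1L^\beta$. These events are independent in $i$.

The probability that $[0,4R]$ contains $m$ consecutive blocks, none of them good, is at most $C(R/j)\,m2^{-m}$. Its sum over the powers of two $j$ is at most $Cm_12^{-m_1}$, which is less than $\eta'/2$ if $m_1$ is large. Outside this event, every interval $[x,x+j]$ under consideration contains a good block.

By Lemma 4.1 and a union bound, with probability $1-o(1)$ we also have, for all these $x$ and $j$,
$$
|M^x_{\tau_{x+j}}(v)|\le j^{1-\alpha/4}\qquad\text{for all }v\ge x.
$$

Consider $X^x$ at time $\tau_{x+j}$. By (3.4), the good block supplies an edge with at least $c_1L^\beta$ crossings. Applying the last inequality of (2.5) to the most crossed edge shows that its clock is at least $cL$. All local drifts of $X^x$ are non-negative, so (2.2) gives
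$$
\sigma^x_{\tau_{x+j}}(x)\ge cL-4j^{1-\alpha/4}\ge cL/2 .
$$
The last inequality holds because $m=O(\log R)$ and $j\ge j_0$. Finally, (2.5) gives $\zeta_x^j\ge c(j/m)^\beta\ge c\,j^\beta(j/R)^\delta$. $\square$

*Proof of Lemma 2.4.* By symmetry we need only count visits to $[(1-\varepsilon)R,\infty)$, where $R=R_n$ and $\varepsilon\le1/10$. Since $2\nu\beta<\min(2,\beta)$, we can fix $\delta>0$ with
$$
2\nu+\delta<1,\qquad\beta(2\nu+\delta)+(2-\beta)_++2\delta<2.\tag{4.6}
$$
Write $S=S_{n_-}$ and $J=\lceil R^{2\nu+\delta}\rceil$, and fix $\eta'>0$. Constants below may depend on $K$, $\delta$ and $\eta'$, but not on $\varepsilon$.

Let $A\in\mathcal F_{n_-}$ be the event that $|S-R|\le\varepsilon R$ and
$$
r_{n_-}(S-j)\le C_*\,j^{1-\beta}(R/j)^\delta\qquad(1\le j\le S).\tag{4.7}
$$
Let $T$ be the minimum of $n_+$ and the first time $k\ge n_-$ at which either $S_k\ge S+J$, or
$$
1/r_k(x)>C_*\big((S-x)\vee J\big)^{\beta-1}\quad\text{for some }x\ge0.\tag{4.8}
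$$

We claim that $\mathbb P(A\cap\{T=n_+\})\ge1-\eta'-o(1)$ if $C_*$ is large. By Theorem 1.2, $|S-R|\le\varepsilon R$ with probability $1-o(1)$. On the event of Lemma 4.2, its lower bound and (2.5) give (4.7). The same lower bound shows that reaching $S+J$ requires at least
$$
c\sum_{j\le J}j^\beta(j/R)^\delta\ge cR^{2+\delta\beta}
$$
crossings of edges $x\ge S$. All of them occur after $n_-$, so $\tau_{S+J}>n_+$ for large $n$. The upper bound of Lemma 4.2 with $N=S+J$, together with (2.4), then excludes (4.8). This proves the claim.

Work on $A$, and let
$$
u(x)=\mathbb E\big[\sigma_T(x)-\sigma_{n_-}(x)\mid\mathcal F_{n_-}\big].
$$
By (2.3), the increment of $D(i)$ over $[n_-,T]$ is at least $-r_{n_-}(i)$. It is non-negative for $i\ge S$, because these edges have not been crossed by time $n_-$. Optional stopping in (2.2) gives, for $0\le v<x$,
$$
u(x)\le u(v)+2\sum_{0\le i\le x\wedge(S-1)}r_{n_-}(i).
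$$
The edges $0\le v<R/2$ have resistance at most $CR^{1-\beta}$ by (4.7), and there are $O(R^2)$ steps in total. The average of $u(v)$ over these edges is therefore at most $CR^{2-\beta}$. Using (4.7) again, we obtain for $x\ge(1-\varepsilon)R-1$
$$
u(x)\le C\sum_{(S-x)\vee1\le j\le2R}j^{1-\beta}(R/j)^\delta.\tag{4.9}
$$

Each step from $[(1-\varepsilon)R,\infty)$ before $T$ crosses an edge $x$ with $-J\le S-x\le3\varepsilon R$. By (4.2) and the definition of $T$, the conditional expected number of crossings of this edge during $[n_-,T)$ is at most
$$
C_*\big((S-x)\vee J\big)^{\beta-1}u(x).
$$
If $S-x\ge J$, then (4.9) bounds this quantity by $C\sum_{j\le2R}(R/j)^\delta\le CR$. These edges contribute at most $C\varepsilon R^2$ in total. The remaining $O(J)$ edges contribute at most
$$
CJ^\beta R^{(2-\beta)_++2\delta}=o(R^2),
$$
by (4.9) and (4.6).

Markov's inequality now bounds the upper limit of the probability in Lemma 2.4 by $2\eta'+C\varepsilon/\eta$. Letting $\varepsilon\to0$ and then $\eta'\to0$ completes the proof. $\square$
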